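# Bilinear sums and primes in almost all short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ and $B$ be Dirichlet polynomials of lengths $M$ and $N$. We save a power over the mean value theorem for $\int_{-T}^T|AB|^2$, away from resonant frequencies, when $T$ is a little smaller than $MN$. On the Lindelöf hypothesis this holds for arbitrary bounded coefficients, with $T=(MN)^{1-\varepsilon}$ and $(MN)^\varepsilon\le M\le (MN)^{1/3-\varepsilon}$. Unconditionally it holds in a smaller range when $A$ is supported on primes. This yields
$$\pi(x+x^\theta)-\pi(x)\gg \frac{x^\theta}{\log x}$$
for almost all $x$, whenever $1/36<\theta<1$.

## 1. Introduction

According to the Prime Number Theorem, the primes near $x$ have density $1/\log x$. A basic question is how short an interval $(x,x+x^\theta]$ can be if it is to reflect this density for almost all $x$. Selberg [Se] showed that every $\theta>0$ is admissible on the Riemann hypothesis. Without it, an asymptotic formula was obtained for $\theta>1/6$ by Huxley [Hu] and for $\theta>2/15$ by Guth and Maynard [GM]. For a lower bound of the correct order, Harman [Ha] reached $1/10$, Watt [Wat] $1/14$, Jia [Ji] $1/20$, and Li [Li] $1/21.5$. We also recall a later refinement by Li to $1/22$.

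Behind these results lies a problem about arbitrary sequences. Let $2\le M\le N$, $X=MN$, and
$$A(t)=\frac1M\sum_{M<m\le 2M}\alpha_m m^{-it},\qquad B(t)=\frac1N\sum_{N<n\le 2N}\beta_n n^{-it},\qquad |\alpha_m|,|\beta_n|\le1.$$
For $1\le T\le X$ put $H=X/T$. The mean value theorem gives
$$\int_{-T}^{T}|A(t)B(t)|^2\,dt\ll X^{o(1)},\tag{1.1}$$
which corresponds to the trivial bound for the variance of $\alpha*\beta$ in intervals of length $H$. A *Type II estimate* is a saving over (1.1). Such a saving is easy when $M\le H$, a fact that is central to the work of Matomäki and Radziwiłł [MR]. For short intervals, large value theorems extend the range to roughly $M\le H^2$. For example, [Li, Lemma 3.1] allows $M\le X^{79/817}$ when $H$ is just above $X^{1/21.5}$.

The aim of this paper is to prove Type II estimates in which $M$ may be an arbitrarily large power of $H$.

**Theorem 1.1.** *Let $\varepsilon>0$.*

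*(i) Let $r\ge2$ be an integer. Suppose that $\alpha$ is supported on primes, $N\ge M^{2r}$ and $H\ge M^{1/(3r)+\varepsilon}$. Then, for some $c=c(r,\varepsilon)>0$ and all $0<T_0\le T$,*
$$\int_{T_0\le|t|\le T}|AB|^2\,dt\ll\sup_{T_0/2\le|t|\le2T}|A(t)|^2+M^{-c}.$$

*(ii) Assume the Lindelöf hypothesis for $\zeta(s)$. Let $\alpha,\beta$ be arbitrary, $X^\varepsilon\le M\le X^{1/3-\varepsilon}$ and $T=X^{1-\varepsilon}$. Then there is a set $\mathcal B$ of measure $O(X^\varepsilon)$ such that, for some $c=c(\varepsilon)>0$,*
$$\int_{[-T,T]\setminus\mathcal B}|AB|^2\,dt\ll X^{-c}.$$

The example $\alpha_m=m^{it_0}$, $\beta_n=n^{it_0}$ shows that some exceptional set is needed. For $H=X^\theta$, part (i) covers $M\le X^\nu$ whenever $\nu<\min(3r\theta,1/(2r+1))$. As $\theta\to0$ this range has order $\sqrt\theta$ instead of $\theta$. The case $r=2$ gives the following unconditional result.

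**Theorem 1.2.** *Let $1/36<\theta<1$ and $C>0$. For all $x\in[X,2X]$ outside a set of measure $O(X(\log X)^{-C})$,*
$$\pi(x+x^\theta)-\pi(x)\gg x^\theta/\log x .$$

Theorem 1.1 also bears on large values of general Dirichlet polynomials. Fix $k\ge4$ and $1/2<\sigma<1$. Applying (ii) to the dyadic pieces of $B=A^{k-1}$, we obtain on the Lindelöf hypothesis
$$\operatorname{meas}\{|t|\le M^{k-\varepsilon}:|A(t)|\ge M^{\sigma-1}\}\ll M^{2k(1-\sigma)-c},$$
with $c=c(k,\sigma,\varepsilon)>0$. For $\varepsilon<2\sigma-1$ this beats every bound obtained by applying the mean value theorem to a power of $A$. The Halász–Turán method [HT] needs $\sigma>3/4$ even on the Lindelöf hypothesis, and [GM] needs $\sigma>7/10$.

It is reported in [Gu, §6.2] that Alpöge announced a proof of the Riemann hypothesis in November 2026. We have not examined it and do not use it. If it stands, then Theorem 1.1(ii) becomes unconditional, and Theorem 1.2 is superseded by Selberg's theorem. Neither part of Theorem 1.1 was, to our knowledge, a known consequence of the Riemann hypothesis. We have not been able to treat $X^{1/3}\le M\le X^{1/2}$ in (ii).

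Our starting point is Richter's proof of the Prime Number Theorem [Ri], in which weights $q1_{q\mid n}$ are inserted into an average by a Turán–Kubilius inequality. We control such weights by traces of matrices, as do Helfgott and Radziwiłł [HR]. The change of variables (2.1) is in the spirit of Walsh's pyramids [Wal] and of Kikuchi matrices [WEM].

## 2. The proof

The Turán–Kubilius inequality allows one to insert an average of the weights $p1_{p\mid n}$ into the mean of any bounded function, but with a very weak error term. We work with a special class of functions, for which a power can be saved.

Throughout, $\mathbb E$ denotes an average over a finite set, and $c$ denotes a positive constant, not always the same, depending only on $r$ and $\varepsilon$. We write $F\lesssim G$ for $F\ll M^{o(1)}G$, and we may take $M$ to be large. Fix a smooth function $W$ with $1_{[1,2]}\le W\le 1_{[1/2,3]}$.

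Call $g\colon(0,\infty)\to\mathbb C$ *regular* if $|g(u)|\le1$ and $|ug'(u)|\le T$. Put
$$\phi_g(v)=\frac1M\sum_m\overline{\alpha_m}\,g(v/m),\qquad F_{m,m'}(v)=W(v/N)\,\overline{\alpha_m}\alpha_{m'}\,g(v/m)\overline{g(v/m')}.$$
Then $W(v/N)|\phi_g(v)|^2=M^{-2}\sum_{m,m'}F_{m,m'}(v)$, and $F'_{m,m'}\ll T/N$ for regular $g$. The basic identity is
$$F_{m,m'}(\vartheta mm')=W(\vartheta mm'/N)\cdot\overline{\alpha_m g(\vartheta m)}\cdot\alpha_{m'}g(\vartheta m').\tag{2.1}$$
Thus $m$ and $m'$ separate when $v$ is fixed. After Mellin inversion of $W$, they also separate when $\vartheta=v/(mm')$ is fixed.

The next two propositions are our main technical results. Both are unconditional.

**Proposition 2.1.** *Under the hypotheses of Theorem 1.1(i), every regular $g$ satisfies*
$$\sum_nW(n/N)|\phi_g(n)|^2=\int W(v/N)|\phi_g(v)|^2\,dv+O(NM^{-c}).$$

**Proposition 2.2.** *Let $X^\varepsilon\le M\le X^{1/3-\varepsilon}$ and $T=X^{1-\varepsilon}$. There is $\delta=\delta(\varepsilon)\in(0,\varepsilon/10]$ with the following property. If $Q=X^\delta$ and $\mathcal L$ is the set of primes in $(Q,2Q]$, then every regular $g$ satisfies*
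$$\sum_nW(n/N)|\phi_g(n)|^2\,\mathbb E_{\ell\in\mathcal L}(\ell1_{\ell\mid n}-1)\ll NX^{-c}.$$

To connect these with Theorem 1.1, put $G=A\overline B$ and $f^\vee(u)=\int f(t)u^{-it}dt$. If $g=f^\vee$, then $\phi_g=(f\overline A)^\vee$. Therefore
$$\Big|\int f\overline G\,dt\Big|^2=\Big|\frac1N\sum_n\beta_n\phi_g(n)\Big|^2\ll\frac1N\sum_nW(n/N)|\phi_g(n)|^2.\tag{2.2}$$
If $f$ is supported in $[-2T,2T]$, Bernstein's inequality gives $|ug'(u)|\le 2T\|g\|_\infty$. Fix a smooth function $\psi_0$ with $1_{[-1,1]}\le\psi_0\le1_{[-2,2]}$.

**Lemma 2.3.** *Write $G=G_1+G_2$, where $G_2$ consists of the terms with $\gcd(m,n)>H$. Then $\int_{-2T}^{2T}|G_2|^2\ll(\log M)/H$, and $(\psi_0(\cdot/U)G_1)^\vee\ll1$ for $0<U\le T$.*

*Proof.* For pairs with $\gcd(m,n)\ge d$, distinct values of $\log(n/m)$ differ by $\gg d^2/X$. In particular, the frequencies of $G_2$ are $\gg1/T$ apart. There are $O(yN/M)$ ratios $n/m$ with reduced denominator $y$, and each has coefficient $O(1/(yN))$. The mean value theorem now gives the first bound.

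An interval of length $1/U$ contains $\log(n/m)$ for $\ll\sum_{d\le H}(1+X/(d^2U))\ll X/U$ terms of $G_1$. The Fourier transform of $\psi_0(\cdot/U)$ is $\ll U(1+U|s|)^{-2}$, and the second bound follows. ∎

*Proof of Theorem 1.1(i) assuming Proposition 2.1.* Let $\psi(t)=\psi_0(t/T)-\psi_0(2t/T_0)$. Put $I=\int\psi|G|^2$ and $E=\int\psi|G_2|^2\ll M^{-c}$, and let $a$ be the supremum of $|A|$ on the support of $\psi$. By Lemma 2.3, $g=(\psi G_1)^\vee$ is a bounded multiple of a regular function. By Plancherel's theorem, $\int|\phi_g(v)|^2dv/v\ll a^2(I+E)$. Hence (2.2) and Proposition 2.1 give
$$I\ll a\sqrt{I+E}+M^{-c}+\sqrt{IE},$$
and so $I\ll a^2+M^{-c}$. ∎

*Proof of Theorem 1.1(ii) assuming Proposition 2.2.* Let $c_1$ be the exponent in Proposition 2.2 and $\eta=\min(c_1/4,\varepsilon/2)$. The function $f_0=\psi_0(\cdot/T)G_1$ has $\|f_0\|_2\lesssim1$. Let $\mathcal B$ be the union of the intervals $[i,i+1)$, $i\in\mathbb Z$, on which $\int|f_0|^2>X^{-\eta}$. Then $|\mathcal B|\lesssim X^\eta$.

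Put $f=f_01_{\mathcal B^c}$ and $g=f^\vee$. Since $\|g\|_\infty\ll1+|\mathcal B|^{1/2}\|f_0\|_2$, the function $X^{-\eta}g$ is regular. By Lemma 2.3 and (1.1), the integral to be bounded is at most $|\int f\overline G|+O(X^{-c})$.

Define vectors $e_t=\sqrt{Q/N}\,(n^{-it})_{n\le3N/Q}$ and an operator $\mathcal Au=\int u(t)\overline{A(t)}e_t\,dt$ on $L^2[-2T,2T]$. Let $f_\ell(t)=f(t)\ell^{-it}$. The entries of $\mathcal Af_\ell$ are $\sqrt{Q/N}\,\phi_g(\ell n)$. By (2.2) and Proposition 2.2, it suffices to prove
$$\mathbb E_{\ell\in\mathcal L}\|\mathcal Af_\ell\|^2\ll X^{-c}.\tag{2.3}$$

Let $Z_R(t)=R^{-1}\sum_mW(m/R)m^{-it}$. The Lindelöf hypothesis gives
$$|Z_R(t)|^2\ll(1+|t|)^{-2}+X^{o(1)}/R\qquad(|t|\le4X).\tag{2.4}$$
Let $\kappa(t)=\max(0,3-|t|)$ and $\mathcal K_A=\int\kappa(t/T)|A(t)|^2e_t\otimes e_t\,dt$, so that $\mathcal A\mathcal A^*\preceq\mathcal K_A$. Since $\hat\kappa\ge0$ and $|\alpha_m|\le W(m/M)$, the entries of $\mathcal K_A$ are bounded in modulus by those of $\mathcal K_{Z_M}$.

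By (2.4) and the mean value theorem, $\mathcal K_{Z_M}\preceq\mathcal K'+\mathcal K''$ with $\mathcal K',\mathcal K''\succeq0$, where
$$\operatorname{tr}\mathcal K'\ll1,\qquad\|\mathcal K''\|\lesssim M^{-1}(TQ/N+1).$$
In particular $\|\mathcal K''\|\ll X^{-\varepsilon/2}$. For $s=\lceil2/\varepsilon\rceil$ we conclude that
$$\operatorname{tr}(\mathcal A^*\mathcal A)^s\le\operatorname{tr}\mathcal K_A^s\le\operatorname{tr}\mathcal K_{Z_M}^s\ll1.$$

Now let $\Gamma=\mathbb E_\ell\, f_\ell\otimes f_\ell$, so that $\operatorname{tr}\Gamma\lesssim1$. Majorizing $1_{\mathcal L}$ by $W(\cdot/Q)$, and using (2.4) and the definition of $\mathcal B$, we get
$$\|\Gamma\|^2\le\mathbb E_{\ell,\ell'}|\langle f_\ell,f_{\ell'}\rangle|^2\lesssim\iint|f(t)f(t')Z_Q(t-t')|^2dt\,dt'\lesssim X^{-\eta}+Q^{-1}.$$
The left side of (2.3) equals $\operatorname{tr}(\mathcal A^*\mathcal A\Gamma)$. By Hölder's inequality for Schatten norms, this is $\ll(\operatorname{tr}\Gamma)^{1-1/s}\|\Gamma\|^{1/s}\ll X^{-c}$. ∎

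For Theorem 1.2 we use Harman's sieve and a theorem of Deshouillers and Iwaniec ([DI]; see also [BCR, §1.1]). If $\Xi_i(s)=\sum_{m\le M_i}\xi_i(m)m^{-s}$, with $M_1\ge M_2$ and $\xi_i(m)\ll m^{o(1)}$, then
$$\int_{-V}^V|\zeta\,\Xi_1\Xi_2(\tfrac12+it)|^2dt\ll(VM_1)^{o(1)}\big(V+V^{1/2}M_1^{3/4}M_2+V^{1/2}M_1M_2^{1/2}+M_1^{7/4}M_2^{3/2}\big).\tag{2.5}$$

*Proof of Theorem 1.2.* Let $\eta>0$ be small in terms of $\theta$. Put
$$T=4X^{1-\theta},\quad T_0=e^{(\log X)^{1/10}},\quad T_1=T_0^2,\quad z=X^{1/6},\quad z_0=e^{(\log X)^{9/10}}.$$
Fix a smooth $K\ge0$ supported in $(0,1)$ with $\int K=1$, and let $\tilde K(s)=\int K(y)e^{sy}dy$. For a sequence $a$, define
$$S_Ua(x)=U\sum_n\frac{a(n)}nK\Big(U\log\frac nx\Big),\qquad\|a\|_*=\int_X^{2X}|S_Ta(x)-S_{T_1}a(x)|\frac{dx}x.$$
Clearly $\|a\|_*\ll X^{-1}\sum_{n\le3X}|a(n)|$. Also $S_Ua(x)=\frac1{2\pi i}\int_{(1)}\sum_na(n)n^{-1-s}\,x^s\tilde K(s/U)\,ds$. Call $a$ *negligible* if $\|a\|_*$ is smaller than every fixed power of $1/\log X$. There are two sources of such sequences.

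*Type I.* Let $a=\xi_1*\xi_2*1$, with $M_1=X^u$ and $M_2=X^v$ as in (2.5). Move the contour to $\Re s=-1/2$. The residue does not depend on $U$. By Plancherel's theorem and (2.5), $a$ is negligible provided that
$$u+\tfrac v2\le\tfrac12+\tfrac\theta4,\qquad\tfrac{3u}4+v\le\tfrac12+\tfrac\theta4,\qquad\tfrac{7u}4+\tfrac{3v}2\le1-\eta.\tag{2.6}$$

*Type II.* Let $a=1_{\mathcal I}*\beta$, where $\beta$ is bounded, $\mathcal I$ is the set of primes in a subinterval of $(M,2M]$, and $z_0/2\le M\le z$. We may restrict $\beta$ to a dyadic range with $N\asymp X/M$. Then, with $\alpha_p=(M/p)1_{\mathcal I}(p)$,
$$\|a\|_*^2\ll\int|AB|^2\,|\tilde K(it/T)-\tilde K(it/T_1)|^2dt.$$
The ranges $|t|\le T_0$ and $|t|\ge TX^\eta$ contribute $O(1/T_0)$. Between them we apply Theorem 1.1(i) with $r=2$. This is allowed because $N\ge M^4$, $X^{\theta-\eta}\ge M^{6(\theta-\eta)}$ and $6(\theta-\eta)>1/6$. By the Vinogradov–Korobov zero-free region, the supremum of $|A|$ is smaller than every power of $1/\log X$. So $a$ is negligible.

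*The minorant.* Let $\rho_y$ be the indicator function of the integers with no prime factor below $y$, and let
$$\mathcal R_\eta=\{(u,v):\ \tfrac16\le v<u,\ \ u+\tfrac v2\le\tfrac12-2\eta,\ \ \tfrac{3u}4+v\le\tfrac12-2\eta\}.$$
Define $\gamma(1)=1$, and $\gamma(p)=-1$ for primes $z\le p\le\sqrt{3X}$. For primes $p=X^u$, $p'=X^v$ with $(u,v)\in\mathcal R_\eta$, define $\gamma(pp')=\log(pp')/\log3X$. Let $\gamma$ vanish elsewhere, and put $\rho^-=\gamma*\rho_z$.

Let $n\in[X,3X]$. If $n$ is prime then $\rho^-(n)=1$, and if $\rho_z(n)=0$ then $\rho^-(n)=0$. Otherwise $n$ has $k\ge1$ distinct prime factors up to $\sqrt{3X}$, and
$$\rho^-(n)\le1-k+(k-1)\frac{\log n}{\log3X}\le0.$$
So $\rho^-$ minorizes the indicator function of the primes on $[X,3X]$.

We claim that $\rho^-$ is negligible. Buchstab's identity reads
$$\rho_z(n)=\rho_{z_0}(n)-\sum_{z_0\le p<z,\ p\mid n}\rho_p(n/p).$$
Let $\tau$ be an arbitrarily large fixed power of $1/\log X$. Cut the range of $p$ into intervals $[P,(1+\tau)P)$ and replace $\rho_p$ by $\rho_P$. This affects only multiples of two primes from the same interval, so it costs $O(\tau\log X)$ in $\|\cdot\|_*$. The resulting sequences are of Type II, since $\gamma*\rho_P$ is bounded on $[1,3X]$.

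In $\gamma*\rho_{z_0}$, cut the range of $p'$ in the same way and freeze the limits for $p$, again at a cost of $O(\tau\log X)$. Expand $\rho_{z_0}(n)=\sum\mu(d)$, summed over the divisors $d$ of $n$ composed of primes below $z_0$. The terms with $d>X^\eta$ are negligible by Rankin's trick. In the others, merge $d$ with $p$ and write $\log pp'=\log p+\log p'$. We obtain Type I sequences satisfying (2.6); for $\gamma(1)$ and $\gamma(p)$ take $(u,v)=(\frac12+2\eta,0)$. This proves the claim.

*The long average.* Let $\omega$ be Buchstab's function. The Prime Number Theorem with its classical error term gives, uniformly for $x\in[X,2X]$,
$$\frac{\log X}6S_{T_1}\rho^-(x)=\omega(6)-\int_{1/6}^{1/2}\omega(6-6u)\frac{du}u+\iint_{\mathcal R_\eta}\omega(6-6u-6v)\Big(\frac1u+\frac1v\Big)du\,dv+o(1).$$
All arguments of $\omega$ are at least $2.4$, and there $0.556\le\omega\le0.568$. Indeed, the upper bound holds on $[2,3]$, where $\omega(u)=(1+\log(u-1))/u$. The lower bound holds on $[2.4,3.4]$ by this formula and $(u\omega(u))'\ge1/2$. Both persist because $u\omega'(u)=\omega(u-1)-\omega(u)$.

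The quadrilateral $\mathcal R_0$ has vertices $(\frac16,\frac16)$, $(\frac5{12},\frac16)$, $(\frac25,\frac15)$, $(\frac27,\frac27)$. Cut it along the diagonal through the first vertex and apply Jensen's inequality on each triangle:
$$\iint_{\mathcal R_0}\Big(\frac1u+\frac1v\Big)du\,dv\ge\frac1{240}\Big(\frac{180}{59}+\frac{45}8\Big)+\frac1{84}\Big(\frac{630}{179}+\frac{630}{137}\Big)>0.132.$$
Since $0.556\cdot1.132-0.568\log3>0.005$, we have $S_{T_1}\rho^-\gg1/\log X$ for small $\eta$. By Markov's inequality the same holds for $S_T\rho^-$ outside a set of the stated measure. Finally, $S_T\rho^-(x)$ involves only $n\in(x,x+x^\theta]$, each with weight $O(x^{-\theta})$. ∎

## 3. Proof of Proposition 2.1

We use two standard tools here and in Section 4. First, suppose that $f\ge0$ is a finite sum of periodic functions on $\mathbb Z$, each of period $O(R)$. Then
$$\sum_{n\le R}f(n)\ll R\cdot(\text{mean value of }f).\tag{3.1}$$
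To see this, majorize $1_{[0,R]}$ by a non-negative function whose Fourier transform is supported in a sufficiently small multiple of $[-1/R,1/R]$, and apply Poisson summation.

Second, we use the matrix Rosenthal inequalities [M+, Corollary 7.4]. Let $X_i$ be independent positive semidefinite random matrices, and let $Y_i$ be independent centred Hermitian ones. For integers $r\ge2$ and $j\ge1$,
$$\mathbf E\operatorname{tr}\Big(\sum X_i\Big)^r\ll_r\operatorname{tr}\Big(\sum\mathbf EX_i\Big)^r+\sum\mathbf E\operatorname{tr}X_i^r,\tag{3.2}$$
$$\mathbf E\operatorname{tr}\Big(\sum Y_i\Big)^{4j}\ll_j\operatorname{tr}\Big(\sum\mathbf EY_i^2\Big)^{2j}+\sum\mathbf E\operatorname{tr}Y_i^{4j}.\tag{3.3}$$

Let $\delta=\min(\varepsilon,1/r)/100$ and fix a prime $q\in(M^\delta,2M^\delta]$. Put
$$D=M^{1/(3r)},\quad J=M^{2\delta},\quad Y=MD/q,\quad L=8D^2J,\quad\Delta=YL/M\asymp M^{1/r+\delta}.$$
Then $L<M$, $2M<Y$ and $2YL<M^2$. Let $\mathcal P$ and $\mathcal Y$ be the sets of primes in $(M,2M]$ and $(Y,2Y]$.

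Choose $y,h_1,h_2,h_3$ independently and uniformly at random. Here $y\in\mathcal Y$, and $h_1,h_2\in(D,2D]$ and $h_3\in(J,2J]$ are integers coprime to $q$. Put $h=h_1h_2h_3\le L$ and $k=q_0y$, where $q_0\in\{1,q\}$ is fixed. Let $\mathcal X$ be the probability space of pairs $(y,h)$. By the divisor bound, each point of $\mathcal X$ has mass $\lesssim1/(M\Delta)$. Define
$$\nu_n(P)=P\cdot\mathbb P(P\mid kn+h).$$

The first lemma is a Turán–Kubilius inequality for the thin set $\{kn+h\}$. It holds although this set has far fewer than $pp'$ elements.

**Lemma 3.1.** *With the supremum taken over functions $U,V$ on $\mathcal P$ bounded by $1$,*
$$\sum_{n\le4N}\ \sup_{U,V}\Big|\mathbb E_{p,p'\in\mathcal P}\,U(p)V(p')\big(\nu_n(pp')-1\big)\Big|\ll NM^{-c}.$$

*Proof.* The terms $p=p'$ contribute $O(N/|\mathcal P|)$, because $\nu_n(p^2)$ has mean value $1$ in $n$. Put $v_p=p1_{p\mid kn+h}-1\in L^2(\mathcal X)$. For $p\ne p'$,
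$$\nu_n(pp')-1=\langle v_p,v_{p'}\rangle+\langle v_p,1\rangle+\langle1,v_{p'}\rangle.\tag{3.4}$$
Let $\mathbf E$ denote the mean value in $n$. With respect to $\mathbf E$, the $v_p$ are independent and centred. Put $\Sigma=\mathbb E_p\mathbf E\,v_p\otimes v_p$.

*Pointwise bounds.* If $p\mid kn+h$, then $p\nmid n$, and $h$ determines $y$ modulo $p$. Hence $\|v_p\|_1\lesssim1$ and $\|v_p\|_2^2\lesssim M$. For distinct points of $\mathcal X$ we have $0<|y'h-yh'|<M^2$. So at most one point satisfies $pp'\mid kn+h$, and
$$|\langle v_p,v_{p'}\rangle|\lesssim M/\Delta\qquad(p\ne p').\tag{3.5}$$
The kernel of $\Sigma$ is $\mathbb E_p(p1_{p\mid y'h-yh'}-1)$. It is $\lesssim1$ off the diagonal and at most $2M$ on it. Therefore
$$\langle\Sigma v_p,v_p\rangle\lesssim\|v_p\|_1^2+\|v_p\|_2^2/\Delta\lesssim M/\Delta.\tag{3.6}$$

*The spectrum of $\Sigma$.* Fix $h$. As $n$ runs modulo $p$, the function $v_p(\cdot,h)$ runs once through the functions $p1_{y\equiv b\ (p)}-1$, with $n\equiv0$ corresponding to $b\equiv0$. Cauchy–Schwarz in $h$, Parseval's identity and the large sieve give
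$$\langle\Sigma f,f\rangle\le\mathbb E_h\mathbb E_p\sum_{a=1}^{p-1}\Big|\mathbb E_yf(y,h)e^{2\pi iay/p}\Big|^2\ll\frac{M^2}{|\mathcal P||\mathcal Y|}\|f\|_2^2.$$
Thus $\|\Sigma\|\lesssim q/D$. With (3.1) and Cauchy–Schwarz, this disposes of the last two terms in (3.4).

The diagonal part of $\Sigma$ has norm $\lesssim1/\Delta$ and trace at most $2M$. The remaining part has Hilbert–Schmidt norm $\lesssim1$ and operator norm $\lesssim q/D$. Hence
$$\operatorname{tr}\Sigma^{2r}\lesssim M\Delta^{1-2r}+(q/D)^{2r-2}.\tag{3.7}$$

*The first term of (3.4).* By averaging over all partitions $\mathcal P=\mathcal P_1\sqcup\mathcal P_2$, we may restrict to $p\in\mathcal P_1$, $p'\in\mathcal P_2$ for a fixed partition. Let $R_i=|\mathcal P|^{-1}\sum_{p\in\mathcal P_i}v_p\otimes v_p$. The resulting bilinear form is at most $(\operatorname{tr}(R_1R_2)^r)^{1/(2r)}$. This trace is a non-negative sum of functions of $n$ with periods at most $(2M)^{2r}\ll N$. By (3.1), it suffices to bound its mean value.

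We apply (3.2) three times, using $\mathbf ER_i\preceq\Sigma$:

- to $R_1^{1/2}R_2R_1^{1/2}$, conditionally on $R_1$;
- to $\Sigma^{1/2}R_1\Sigma^{1/2}$;
- to the scalar sums $\langle R_1v_{p'},v_{p'}\rangle$ with $p'\in\mathcal P_2$, conditionally on $v_{p'}$.

The result is
$$\mathbf E\operatorname{tr}(R_1R_2)^r\ll\operatorname{tr}\Sigma^{2r}+\sum_p\mathbf E\Big(\frac{\langle\Sigma v_p,v_p\rangle}{|\mathcal P|}\Big)^r+\sum_{p\ne p'}\mathbf E\Big|\frac{\langle v_p,v_{p'}\rangle}{|\mathcal P|}\Big|^{2r}.$$
By (3.6), the second term is $\lesssim M\Delta^{-r}\asymp M^{-r\delta}$. By (3.5) and (3.6), the third is
$$\lesssim\Delta^{2-2r}\,\mathbb E_p\mathbf E\langle\Sigma v_p,v_p\rangle\lesssim M\Delta^{1-2r}.$$
Together with (3.7), this proves the lemma. ∎

The second lemma studies the same equation $kn+h=bpp'$ with $b$ and $k$ fixed. This is where the factorization of $h$ is used.

**Lemma 3.2.** *There are $\lambda_y\ge0$ with $\mathbb E_y\lambda_y\ll M^{-c}$ such that, for all $y\in\mathcal Y$, all $b$ coprime to $k$ and all $U,V$ bounded by $1$,*
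$$\Big|\mathbb E_{p,p'}U(p)V(p')\big(\varphi(k)\,\mathbb P_h(h\equiv bpp'\bmod k)-1\big)\Big|\lesssim\lambda_y.$$

*Proof.* Take $\lambda_y=\max|\mathbb E\chi(h_3)|$, over the non-principal characters $\chi$ modulo $k$. By orthogonality, the left side is at most
$$\lambda_y\sum_\chi|\mathbb E\,U(p)\chi(ph_1)|\,|\mathbb E\,V(p')\chi(p'h_2)|.$$
The sum is $\lesssim1$ by Cauchy–Schwarz and orthogonality. Indeed, $k\le2MD$, and $ph_1\le4MD$ takes each value with probability $\lesssim1/(MD)$.

A character of conductor $q$ has $\mathbb E\chi(h_3)\ll q/J$. The others have conductor $y$ or $qy$, which is below $M^2$. Fix an integer $s$ with $J^s\ge M^4$. By the multiplicative large sieve, the sum of $|\mathbb E\chi(h_3)|^{2s}$ over all primitive characters of conductor at most $M^2$ is $\lesssim1$. So $\mathbb E_y\lambda_y\lesssim q/J+Y^{-1/(2s)}$. ∎

*Proof of Proposition 2.1.* Write $P=pp'$ and $F=F_{p,p'}$. It suffices to compare $S_0=\sum_n\mathbb E_{p,p'}F(n)$ with the corresponding integral. By Lemma 3.1, up to an error $O(NM^{-c})$, the sum $S_0$ equals
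$$\sum_n\mathbb E_{p,p'}F(n)\nu_n(P)=\mathbb E_{y,h}\,\mathbb E_{p,p'}\sum_bP\,1_{h\equiv bP\ (k)}\,F\Big(\frac{bP-h}k\Big).$$
We have $(h/k)(T/N)\ll M^{3\delta-\varepsilon}$ and $\sum_{n\le4N}\nu_n(P)\ll N$. So we may replace the argument of $F$ by $bP/k$, with an error of the same kind.

Only $b\asymp kN/M^2$ contribute. For each such $b$, identity (2.1) and Mellin inversion express $PF(bP/k)$ as an integral of products $U(p)V(p')$ against a measure of total variation $O(M^2)$. Lemma 3.2 therefore lets us replace the congruence condition by $1_{(b,k)=1}/\varphi(k)$. Replacing this in turn by $1/k$ costs $O(N/q)$. We have proved, for both values of $q_0$, that
$$\sum_n\mathbb E_{p,p'}F(n)=\mathbb E_y\frac1{q_0y}\sum_b\mathbb E_{p,p'}\,P\,F\Big(\frac{bP}{q_0y}\Big)+O(NM^{-c}).\tag{3.8}$$

Let $S_i=q^{-i}\sum_n\mathbb E_{p,p'}F(n/q^i)$. The hypotheses remain true when $N$ and $g$ are replaced by $q^iN$ and $g(\cdot/q^i)$. Apply (3.8) to $S_i$ with $q_0=q$, and to $S_{i+1}$ with $q_0=1$. The main terms coincide, so $S_{i+1}=S_i+O(NM^{-c})$. After a bounded number of steps $q^i\ge M^2$. The Riemann sum $S_i$ then differs from the integral by $O(Tq^{-i})=O(N/M)$. ∎

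## 4. Proof of Proposition 2.2

A trace estimate normally loses a factor equal to the number of vertices. The following combinatorial lemma almost removes this loss. It is related to the graph decompositions of Arora, Barak and Steurer [ABS].

**Lemma 4.1.** *Let $0<a<1$ and $\kappa=(1-a)/(1+a)$. Every graph with $V$ vertices and $E\ge1$ edges carries a symmetric probability measure $\mu$ on its oriented edges with the following property. If $\pi$ is the marginal of $\mu$, then the matrix $\mathsf P(x,y)=\mu(x,y)/\sqrt{\pi(x)\pi(y)}$ on the support of $\pi$ satisfies*
$$\mathsf P(x,y)\le V^{1+a}/E\qquad\text{and}\qquad\operatorname{tr}\mathsf P^{2j}\le4^jV^{\kappa^j}\quad(j\ge1).$$

*Proof.* Let $\mathsf A$ be the adjacency matrix. Put $q=2/(1+a)$ and $q'=2/(1-a)$. Choose $f\ge0$ with $\|f\|_q=1$ so as to maximize $\lambda=\langle\mathsf Af,f\rangle$. Testing with a constant function shows that $\lambda\ge E/V^{1+a}$. On the support of $f$ we have $\mathsf Af=\lambda f^{q-1}$. So $\mu(x,y)=\mathsf A(x,y)f(x)f(y)/\lambda$ has marginal $\pi=f^q$, and $\mathsf P(x,y)\le1/\lambda$.

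Let $\mathsf T$ be the Markov operator of $\mu$, which is unitarily equivalent to $\mathsf P$. Maximality, applied to a sum of two non-negative unit vectors, gives $|\langle\mathsf Af_1,f_2\rangle|\le2\lambda\|f_1\|_q\|f_2\|_q$. Hence $\mathsf T\colon L^q(\pi)\to L^{q'}(\pi)$ has norm at most $2$. Also, $\mathsf T$ is a contraction of $L^1(\pi)$. By interpolation, $\mathsf T\colon L^{1/(1-\sigma)}\to L^{1/(1-\sigma/\kappa)}$ has norm at most $2$ for $0\le\sigma\le1/q'$.

Since $\kappa/2\le1/q'$, we may start from $\sigma=\kappa^j/2$ and apply this $j$ times. We obtain
$$\operatorname{tr}\mathsf P^{2j}=\sum_x\pi(x)\big\|\mathsf T^j(1_x/\pi(x))\big\|_2^2\le4^j\sum_x\pi(x)^{1-\kappa^j}\le4^jV^{\kappa^j}.\qquad∎$$

*Proof of Proposition 2.2.* Take $a=\varepsilon/100$. Choose an integer $j\ge4/\varepsilon$ so large that $\kappa^j\le\varepsilon/(20j)$, and let $\delta=\varepsilon/(10j)$. Put
$$Z=X^{\varepsilon/100},\qquad L=X^{\varepsilon/2}/M,\qquad\Theta=N/M^2\ge X^{3\varepsilon}.$$
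For $P=mm'$, let $w(n,P)=\mathbb E_{\ell\in\mathcal L}1_{\ell\nmid P}(\ell1_{\ell\mid n}-1)$. A non-zero integer of size $X^{O(1)}$ has $O(1)$ divisors in $\mathcal L$, so $w\lesssim1$.

Expand $|\phi_g(n)|^2$. Each of the following changes costs $O(NX^{-c})$:

- omitting the primes $\ell\mid P$;
- discarding the terms with $\gcd(n,P)>Z$;
- replacing $F_{m,m'}(n)$ by its average over $[n-L,n+L]$.

In that average substitute $v=\vartheta P$, so that $\vartheta\in[\Theta/8,3\Theta]$.

For each $\vartheta$, form a bipartite graph on two copies of $\mathbb Z\cap(M,2M]$. Join $m$ to $m'$ by an edge $e$ if, with $P_e=mm'$, there is an integer $n_e$ such that $|\vartheta P_e-n_e|\le L$ and $\gcd(n_e,P_e)\le Z$. Let
$$\mathcal N(\vartheta)=\sup_{|U|,|U'|\le1}\Big|\sum_{e=(m,m')}w(n_e,P_e)U(m)U'(m')\Big|.$$
By (2.1) and Mellin inversion, what remains of our sum is $\ll L^{-1}\int_{\Theta/8}^{3\Theta}\mathcal N(\vartheta)\,d\vartheta$. It therefore suffices to prove, for every $\vartheta_0\in[0,1)$, that
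$$\mathbb E_{k\le3\Theta}\,\mathcal N(\vartheta_0+k)\ll MX^{\varepsilon/2-c}.\tag{4.1}$$

The graph for $\vartheta_0+k$ does not depend on $k$. Only the labels change, from $n_e$ to $n_e+kP_e$. From now on $n_e$ refers to $\vartheta_0$, and we put $\rho_e=n_e/P_e$.

Fix a vertex $m$ and the value $d=\gcd(n_e,m')\le Z$. The fractions $n_e/m'$ are then distinct, have reduced denominators at most $2M/d$, and lie within $L/M$ of $\vartheta_0m$. There are $O(1+LM/d^2)$ of them. So all degrees are at most some $\Delta\asymp X^{\varepsilon/2}$. Moreover, at each vertex at most $Z$ edges share a value of $\rho_e$.

Give every oriented edge weight $1$. As long as more than $M\Delta^{0.9}$ edges have positive weight, apply Lemma 4.1 to those edges and subtract the largest possible multiple of $\mu$. Each step removes an edge, so the process stops. The remaining edges make an acceptable contribution to (4.1). The multiples subtracted have total mass $O(M\Delta)$ and do not depend on $k$. Since $\|\mathsf P\|\le1$, each of their matrices satisfies
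$$\mathsf P(x,y)\le\Delta^{-0.8},\qquad\operatorname{tr}\mathsf P^{4j}\le\operatorname{tr}\mathsf P^{2j}\ll Q^{1/2}.\tag{4.2}$$

Let $\mathsf P_k$ be obtained from $\mathsf P$ by multiplying the entry at $e$ by $w(n_e+kP_e,P_e)$. The $\mu$-average of $wUU'$ has modulus at most $\|\mathsf P_k\|$. So (4.1) will follow from
$$\mathbb E_{k\le3\Theta}\operatorname{tr}\mathsf P_k^{4j}\lesssim Q^{-1/2}.\tag{4.3}$$
Since $(2Q)^{4j}\ll\Theta$, the principle (3.1) allows us to treat the residues of $k$ modulo the primes $\ell\in\mathcal L$ as independent and uniform. Then $\mathsf P_k=\sum_\ell Y_\ell$ is a sum of independent centred matrices, where
$$Y_\ell(e)=|\mathcal L|^{-1}\,\mathsf P(e)\,1_{\ell\nmid P_e}\big(\ell1_{k\equiv-\rho_e\ (\ell)}-1\big).$$
We bound the two terms of (3.3). In both we use the fact that, if $\rho_e\ne\rho_{e'}$, then $\rho_e\equiv\rho_{e'}\pmod\ell$ for only $O(1)$ primes $\ell\in\mathcal L$.

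For the first term, the covariance of the two brackets is $\ell1_{\rho_e\equiv\rho_{e'}\ (\ell)}-1$. So the entries of $\sum_\ell\mathbf EY_\ell^2$ are $\lesssim$ those of $Q^{-1}\mathsf P^2+\mathsf R$, where $\mathsf R$ is the part of $\mathsf P^2$ coming from paths $e,e'$ with $\rho_e=\rho_{e'}$. The matrix $\mathsf R$ is symmetric, with row sums at most $\Delta Z\Delta^{-1.6}\le\Delta^{-1/2}$. Hence
$$\operatorname{tr}\Big(\sum_\ell\mathbf EY_\ell^2\Big)^{2j}\lesssim Q^{-2j}\operatorname{tr}\mathsf P^{4j}+M\Delta^{-j}.$$

For the second term, let $\mathsf P_{\ell,b}$ be the restriction of $\mathsf P$ to the edges with $\ell\nmid P_e$ and $\rho_e\equiv b\pmod\ell$. The triangle inequality for the Schatten norm gives
$$\sum_\ell\mathbf E\operatorname{tr}Y_\ell^{4j}\lesssim Q^{-1}\sum_\ell\sum_{b\bmod\ell}\operatorname{tr}\mathsf P_{\ell,b}^{4j}+Q^{1-4j}\operatorname{tr}\mathsf P^{4j}.$$
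Expand the traces as sums over closed walks. A walk along which $\rho_e$ is not constant is counted for $O(1)$ pairs $(\ell,b)$. There are $O(M\Delta Z^{4j})$ other walks. Each has weight at most $\Delta^{-3.2j}$ and is counted at most $|\mathcal L|$ times. So the second term is $\lesssim Q^{-1}\operatorname{tr}\mathsf P^{4j}+M\Delta^{-j}$.

Since $M\Delta^{-j}\ll1/X$, the bound (4.3) follows from (4.2). ∎
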